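\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\Cost}{\mathcal C}
\newcommand{\h}{\mathfrak h}
\newcommand{\e}{\mathfrak e}
\newcommand{\Res}{\mathsf R}
\newcommand{\ann}{\mathsf a}
\newcommand{\q}{\mathsf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vn}{V_{\rm n}}
\newcommand{\Vc}{V_{\rm c}}
\newcommand{\Ws}{W_{\rm s}}
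\newcommand{\Wr}{W_{\rm r}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\title[Excess charge in the no-pair model]{Excess charge in the no-pair
Dirac--Coulomb model of atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove the ionization conjecture for the many-electron no-pair
Dirac--Coulomb Hamiltonian. In the Furry picture, a nucleus with
$\alpha Z\le\kappa<1$ binds at most $Z+C_\kappa$ electrons, and the
ionization energy of the neutral atom is at most $C_\kappa$ Hartree. The
constant depends neither on $Z$ nor on $\alpha$. The same holds in screened
pictures, and for the Brown--Ravenhall operator at every subcritical
coupling. For molecules with $K$ nuclei which satisfy a subcriticality
condition, the excess charge is at most a constant times $K$. Ground states
at the ionization threshold are included. The proof couples the electrons
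to classical charges and minimizes over these as well. The second variation
bounds the correlation between the local electron number and the screened
potential. This yields a Thomas--Fermi inequality for the exact density, to
which the maximum principle applies.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

If nuclei of total charge $Z$ bind $N$ electrons, the difference $Q=N-Z$ is
called the excess charge. Isolated atoms are observed to have $Q\le1$. The
ionization conjecture asserts that $Q$ is bounded by a constant per nucleus,
however large the nuclear charges are. A companion conjecture asserts that
the ionization energies of neutral atoms are bounded.

For the nonrelativistic many-electron Hamiltonian, Lieb \cite{Lieb} proved
$N<2Z+K$, where $K$ is the number of nuclei. Bounds $Q=o(Z)$ for atoms
followed in \cite{LSST,FS,SSS}. Uniform bounds were first obtained in
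approximate theories, by Benguria and Lieb \cite{BL} for the
Thomas--Fermi--Weizs\"acker functional and by Solovej \cite{Solovej} for
Hartree--Fock atoms. A recent OpenAI preprint \cite{OpenAI} proves both
conjectures for the nonrelativistic Hamiltonian itself, with binding
understood as strict binding.

The conjectures concern heavy atoms, whose inner electrons are relativistic.
With the scalar kinetic energy of Chandrasekhar, which is stable only for
$Z\le87$ at the physical coupling, Dall'Acqua and Solovej \cite{DS} obtained
a uniform bound in Hartree--Fock theory. Many-body bounds of order $Z$ for
that kinetic energy are due to Lieb \cite{Lieb}, Nam \cite{Nam}, and Schulz
(see \cite[Section~1]{BS}). Benguria and Siedentop \cite{BS} recently proved
an explicit uniform bound for the exchange-free Engel--Dreizler density
functional, and pointed out how few results exist for microscopic
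relativistic models. Their paper is our starting point.

We study the standard microscopic model of relativistic quantum chemistry,
the no-pair Hamiltonian of Brown and Ravenhall \cite{BR} and Sucher
\cite{Sucher}. It is the many-electron Dirac--Coulomb operator, compressed
to the positive spectral subspace of a one-particle Dirac operator. The
choice of the latter is called the picture. HVZ theorems and the existence
of bound states for $N\le Z$ were proved by Morozov and Vugalter \cite{MV}
in the free picture, and by Matte and Stockmeyer \cite{MS} in a general
class of pictures. We are not aware of any earlier upper bound on the number
of bound electrons in these models, even one that grows with $Z$.

Theorem~\ref{thm:main} gives $Q\le CK$, and Theorem~\ref{thm:energy} bounds
the atomic ionization energy. For atoms in the Furry and free pictures, both
hold at every subcritical coupling, and therefore cover all known elements.

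Four elements of our strategy are present in \cite{OpenAI}: minimization
over all particle numbers, a local length that measures nearby nuclear
charge, a nested decomposition of the empty annuli, and the use of a
positive Thomas--Fermi subsolution. The central step there is to condition
the ground state on noisy observations of the electron positions. This
multiplies the wave function by a function of all coordinates, which takes
it out of the no-pair space, and outside that space the energy is unbounded
below. We use a variational construction which stays in the no-pair space.

The construction has two parts. First, we allow a classical repulsive fluid
to enter the system at a price. Minimality then gives an upper bound on the
screened potential as an \emph{operator} inequality. A sum rule shows that
the fluid is absent when the price is a large multiple of the Sommerfeld
potential. Second, we add very small probe charges of either sign. At a
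joint minimizer the static susceptibility of the screened potential is
bounded, and this decouples the potential from the local electron number.
The mean potential of the minimizer is then positive, so that it has fewer
than $Z$ electrons. Comparing energies gives the theorem.

Bounding a correlation by a susceptibility and a double commutator is a
known device in many-body theory \cite{PS}. Small perturbations which
suppress fluctuations are familiar from spin glasses \cite{GG}. Commutator
estimates for Dirac projections, of the type in Lemma~\ref{lem:comm}, were
developed in \cite{MS}.

The results are stated in Section~\ref{sec:model}. Section~\ref{sec:one}
contains the one-particle estimates and Section~\ref{sec:var} the
variational framework. The exterior estimates and the nonlinear comparison
occupy Sections~\ref{sec:ext} and~\ref{sec:comp}, and the theorems are
proved in Section~\ref{sec:charge}. The appendix verifies the hypotheses for
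the usual pictures.

\section{The Hamiltonian and the main results}\label{sec:model}

We use Hartree units, so the speed of light is $c=\alpha^{-1}$. The free
Dirac operator on $L^2(\R^3;\mathbb C^4)$ is
$D_0=-ic\,\boldsymbol\alpha\cdot\nabla+c^2\beta$. The nuclei have real
charges $Z_k\ge1$ and distinct positions $R_1,\dots,R_K$. Put
\[
 r_k=|x-R_k|,\qquad Z=\sum_kZ_k,\qquad \nu=\sum_kZ_k\delta_{R_k},\qquad
 V=\sum_k\frac{Z_k}{r_k}.
\]
A \emph{picture} is a real potential $W$ which is $C^1$ away from the nuclei.
The free picture is $W=0$ and the Furry picture is $W=V$. For $0<\theta<1$,
we call the system \emph{$\theta$-admissible} if the following hold.
\begin{itemize}
\item[(A1)] $\sum_kZ_k/\max\{r_k,1/c\}\le(1-\theta)c^2$ on $\R^3$.
\item[(A2)] $|W|\le V$ and $|\nabla W|\le\theta^{-1}\sum_kZ_kr_k^{-2}$.
\item[(A3)] The operator $D_0-W$ on $H^1$ has a self-adjoint extension $D$
 with $|D|\ge\theta|D_0|$.
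\item[(A4)] With $\Lambda=\one_{(0,\infty)}(D)$ and
 $\h=\operatorname{ran}\Lambda$, one has
 $D_0-V\ge\theta|D_0|-c^2/\theta$ as forms on $\h\cap H^{1/2}$.
\end{itemize}
Condition (A1) keeps the nuclear potential, smeared over a Compton length,
below the rest energy. It implies $c\ge1$, and for an atom it reads
$\alpha Z\le1-\theta$. Condition (A3) is a spectral gap, and (A4) is
subcritical stability for one electron.

The no-pair Hamiltonian $H_N$ is defined by the closed semibounded form of
\begin{equation}\label{eq:H}
 \sum_{i=1}^N(D_0-c^2-V)_i+\sum_{i<j}\frac1{|x_i-x_j|}
\end{equation}
on the $H^{1/2}$ functions in $\bigwedge^N\h$. Let
$E_N=\inf\operatorname{spec}H_N$ and $E_0=0$. We show in
Section~\ref{sec:add} that $E_N\le E_{N-1}$. We say that the system
\emph{binds $N$ electrons} if $E_N<E_{N-1}$ or if $E_N$ is an eigenvalue of
$H_N$.

\begin{theorem}[Excess charge]\label{thm:main}
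For every $\theta\in(0,1)$ there is a constant $C_\theta$ such that a
$\theta$-admissible system can bind $N$ electrons only if
\begin{equation}\label{eq:main}
 \boxed{\,N-Z\le C_\theta K.\,}
\end{equation}
\end{theorem}

\begin{theorem}[Ionization energy]\label{thm:energy}
Let a $\theta$-admissible system have one nucleus, and let $n$ be the
largest integer smaller than $Z$. Then $E_n-\inf_NE_N\le C_\theta$. In
particular, $E_{Z-1}-E_Z\le C_\theta$ for integer $Z$.
\end{theorem}

Let $\kappa_{\rm B}=2/(2/\pi+\pi/2)$ be the critical coupling of the free
picture \cite{EPS}.

\begin{corollary}[Atoms]\label{cor:atoms}
Let $K=1$ and $\alpha Z\le\kappa$, with $\kappa<1$ in the Furry picture or
$\kappa<\kappa_{\rm B}$ in the free picture. Then the atom binds at most
$Z+C_\kappa$ electrons. For integer $Z$, the ionization energy of the
neutral atom is at most $C_\kappa$.
\end{corollary}

\begin{corollary}[Molecules and screened pictures]\label{cor:molecules}
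Let $\alpha Z_k\le\kappa<1$ for all $k$, and let $R_{\min}\in(0,\infty]$ be
the smallest distance between nuclei. Let $W=V-V_{\rm scr}$ be a picture
with $0\le V_{\rm scr}\le V$ and $|\nabla V_{\rm scr}|\le\sum_kZ_kr_k^{-2}$.
If
\begin{equation}\label{eq:geometry}
 \frac{11c}{R_{\min}}+2\max_k\sum_{l\ne k}\frac{Z_l}{|R_k-R_l|}
 +\sup V_{\rm scr}\le\frac{1-\kappa}2c^2,
\end{equation}
then the system binds at most $Z+C_\kappa K$ electrons. For
$\kappa<\kappa_{\rm B}$ the same conclusion holds in the free picture,
provided either \eqref{eq:geometry} holds with $V_{\rm scr}=0$, or
$\alpha Z\le\kappa$.
\end{corollary}

Both corollaries follow from the theorems, because these systems are
$\theta$-admissible with $\theta$ depending only on $\kappa$; see
Appendix~\ref{app:pictures}. Condition \eqref{eq:geometry} allows any total
charge if the nuclei are sufficiently spread out. We do not compute the
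constants, and the method does not approach the sharp bound $Q\le1$. The
critical couplings themselves are not covered.

\section{Commutators and one-particle coercivity}\label{sec:one}

Constants $C$, and those implicit in $\lesssim$ and $\asymp$, depend only on
$\theta$ unless stated otherwise. We write $O[\xi]$ for the quadratic form
of an operator or function $O$, and set
\[
 T=|D_0|-c^2,\qquad\norm\xi_+^2=|D_0|[\xi],\qquad v_y(x)=|x-y|^{-1},\qquad
 U_\sigma=\sigma*|\cdot|^{-1}.
\]
Further, $\Lambda_0=\one_{(0,\infty)}(D_0)$ and $\Lambda^\perp=1-\Lambda$.
The estimates of this section also hold, with the same proofs, for spinors
depending on additional variables.

\subsection{Weights and commutators}

A \emph{weight} is a positive continuous function with
$a(x)\le C_a(1+c|x-y|)^{p_a}a(y)$ for all $x,y$. Sums, products, real powers
and minima of weights are weights. Estimates may depend on $C_a$ and $p_a$;
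these will always be bounded in terms of $\theta$.

If $f$ is bounded and Lipschitz, possibly vector valued, and $|\nabla f|\le g$
for a weight $g$, then
\begin{equation}\label{eq:product}
 T[f\xi]\le2\norm f_\infty^2T[\xi]+C\norm{g\xi}^2.
\end{equation}
This follows from $T[\xi]=\iint c^5k(c(x-y))|\xi(x)-\xi(y)|^2$, where $k\ge0$
is $O(|x|^{-4})$ and decays exponentially \cite[Theorem~7.12]{LL}.

Define
\[
 Y=\sum_k\frac{Z_k}{r_k}\one_{\{r_k<1/c\}},\qquad
 z=\frac1c\sum_k\frac{Z_k}{(1+cr_k)^3}.
\]
Then $z$ is a weight with $|\nabla z|\le3cz$. By (A1), $z\le1$ and
$V\le Y+c^2$. Moreover,
\begin{equation}\label{eq:Y}
 (Y/z)^2\lesssim D_0^2,\qquad Y/z\lesssim|D_0|.
\end{equation}
Indeed, Cauchy--Schwarz gives
$Y^2\lesssim cz\sum_kZ_kr_k^{-2}\one_{\{r_k<1/c\}}$. By Hardy's inequality in
each ball $\{r_k<1/c\}$, on which $z\asymp z(R_k)$,
\[
 \norm{(Y/z)\xi}^2\lesssim\sum_k\int_{\{r_k<1/c\}}\frac{cZ_k}z
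 \bigl(|\nabla\xi|^2+c^2|\xi|^2\bigr)\lesssim\norm{D_0\xi}^2.
\]
The second bound follows by operator monotonicity of the square root.

In particular $W^2\lesssim D_0^2$, so $|D|\asymp|D_0|$ by (A3). Hence
$\Lambda$ is bounded on $H^{1/2}$, and
$\operatorname{dom}D=\{\xi\in H^{1/2}:(D_0-W)\xi\in L^2\}$. This domain is
invariant under bounded Lipschitz functions $f$, and
$[D,f]=-ic\,\boldsymbol\alpha\cdot\nabla f$.

\begin{lemma}\label{lem:comm}
Let $a,g$ be weights, let $f$ be real, bounded and Lipschitz with
$|\nabla f|\le g$, and put $\Xi_f=[\Lambda,f]$. Then, for every $y$,
\[
 \norm{\Xi_f\xi}_+\lesssim\norm{g\xi},\qquad
 \norm{a\Xi_f\xi}\lesssim c^{-1}\norm{ag\xi},\qquad
 \norm{av_y^{1/2}\Xi_f\xi}\lesssim c^{-1}\norm{agv_y^{1/2}\xi}.
\]
The same bounds hold with $[\Xi_f,f]$ and $g^2/c$ in place of $\Xi_f$ and
$g$. Also $\norm{a\Lambda\xi}\lesssim\norm{a\xi}$. All assertions hold for
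$\Lambda_0$ as well.
\end{lemma}
\begin{proof}
Replacing $a$ by the comparable function $\sup_ya(y)e^{-\theta c|x-y|/2}$,
we may assume $|\nabla\log a|\le\theta c/2$. By truncation and Fatou's lemma
we may also assume that $a^{\pm1}$ are bounded. Then $aDa^{-1}-D$ has norm
at most $\theta c^2/2$. For $\Res_s=(D-is)^{-1}$, $s\in\R$, a Neumann series
gives
\begin{equation}\label{eq:resolvent}
 \norm{a\Res_s\xi}\lesssim(c^2+|s|)^{-1}\norm{a\xi},\qquad
 \norm{a\Res_s\xi}_+\lesssim(c^2+|s|)^{-1/2}\norm{a\xi}.
\end{equation}
The function $n_y=(|x-y|+1/c)^{-1}\le v_y$ is a weight. By Kato's inequality,
\begin{equation}\label{eq:kato}
 v_y=(1+v_y/c)\,n_y,\qquad 1+v_y/c\lesssim c^{-2}|D_0|.
\end{equation}
So the second bound in \eqref{eq:resolvent}, used for the regularization of
$an_y^{1/2}$, gives
\[
 \norm{av_y^{1/2}\Res_s\xi}\lesssim
 c^{-1}(c^2+|s|)^{-1/2}\norm{an_y^{1/2}\xi}.
\]
The formula $\operatorname{sgn}D=\pi^{-1}\,\mathrm{p.v.}\int\Res_s\dd s$
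yields
\[
 \Xi_f=-\frac1{2\pi}\int\Res_s[D,f]\Res_s\dd s,\qquad
 [\Xi_f,f]=\frac1\pi\int\Res_s[D,f]\Res_s[D,f]\Res_s\dd s.
\]
Estimate the leftmost resolvent in the required norm, use $|[D,f]|\le cg$,
and apply the first bound in \eqref{eq:resolvent} to the other resolvents.
Integration in $s$ gives the commutator bounds. The bound on $\Lambda$
follows from $a\Lambda=\Lambda a-\Xi_a$.
\end{proof}

For $u\in\h$ one has $\Xi_fu=-\Lambda^\perp fu$. Pairing this vector with a
potential gains a second commutator. For a function $w$, let $w_{\rm s}$ be
its convolution with $c^3j(c\,\cdot)$, where $j$ is a fixed smooth radial
probability density supported in $\{1\le|x|\le2\}$.

\begin{lemma}\label{lem:potential}
Let $f,g$ be as in Lemma~\ref{lem:comm}, and let $u\in\h\cap H^{1/2}$.

\emph{(a)} If $w$ is real, bounded and Lipschitz, and $|\nabla w|\le g_1$
for a weight $g_1$, then
$|\langle\Xi_fu,wu\rangle|\lesssim c^{-2}\int gg_1|u|^2$.

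\emph{(b)} Put $v_y^\sharp=v_y/(1+c|x-y|)$ and
$W^\sharp=\sum_kZ_kv_{R_k}^\sharp$. For $w=v_y$ and for $w=W$,
\[
 |\langle\Xi_fu,wu\rangle|\lesssim c^{-1}\int gw^\sharp|u|^2.
\]
\end{lemma}
\begin{proof}
In (a), $\langle\Xi_fu,wu\rangle=-\langle\Xi_fu,\Xi_wu\rangle$. Apply
Cauchy--Schwarz and Lemma~\ref{lem:comm} with the weights
$(g_1/g)^{\pm1/2}$.

In (b), the gradient bound on $w$ gives $|\nabla w_{\rm s}|\lesssim g_1$,
where $g_1=n_y^2$ or $g_1=\sum_kZ_kn_{R_k}^2$, respectively. In both cases
$g_1\le cw^\sharp$, so (a) handles $w_{\rm s}$. Integration along rays gives
\[
 |w-w_{\rm s}|(x)\lesssim\int_{B(x,2/c)}\frac{|\nabla w(x')|}{|x-x'|^2}\dd x'
 \lesssim w^\sharp(x).
\]
The contribution of $w-w_{\rm s}$ is thus at most
$C\norm{(w^\sharp/g)^{1/2}\Xi_fu}\,\norm{(gw^\sharp)^{1/2}u}$. Apply the
third bound of Lemma~\ref{lem:comm} to each summand of $w^\sharp$.
\end{proof}

By Cauchy--Schwarz and (A1), $c^{-1}\sum_kZ_k(1+cr_k)^{-2}\le z^{1/2}$. With
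$\Wr=W-\Ws$, Newton's theorem and the preceding proof therefore give
\begin{equation}\label{eq:W}
 |\Ws|\le(1-\theta)c^2,\qquad|\nabla\Ws|\lesssim c^3z^{1/2},\qquad
 |\Wr|\lesssim Y+c^2z^{1/2}.
\end{equation}

\begin{lemma}[Upper spinors]\label{lem:upper}
If $\xi\in H^1$ and $\beta\xi=\xi$, then
$\norm{\Lambda^\perp\xi}_+^2\lesssim\norm{\nabla\xi}^2+(Y+c^2z)[\xi]$.
\end{lemma}
\begin{proof}
Put $\xi'=\Lambda^\perp\xi$. Since
$D\xi=(c^2-\Ws)\xi-ic\,\boldsymbol\alpha\cdot\nabla\xi-\Wr\xi$,
\[
 |D|[\xi']=-\langle\xi',D\xi\rangle=-(c^2-\Ws)[\xi']
 +\langle\xi',ic\,\boldsymbol\alpha\cdot\nabla\xi+\Wr\xi-\Xi_{\Ws}\xi\rangle.
\]
The first term on the right is nonpositive. For the second use
\eqref{eq:W}, Lemma~\ref{lem:comm}, and
$(c^2+Y)[\xi']\lesssim\norm{\xi'}_+^2\lesssim|D|[\xi']$.
\end{proof}

\subsection{Coercivity}

The error $c^2$ in (A4) is far too large for the outer electrons. We now
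confine it to the vicinity of the nuclei.

\begin{proposition}\label{prop:coercive}
For all $\xi\in H^{1/2}$,
\[
 (D_0-c^2-Y)[\xi]\ge C^{-1}(T+Y)[\xi]-Cc^2z[\xi]-C\norm{\Lambda^\perp\xi}_+^2.
\]
\end{proposition}
\begin{proof}
Write $D_0-c^2-Y=T-\q$, where $\q=2|D_0|\Lambda_0^\perp+Y$ satisfies
$0\le\q\lesssim|D_0|$. Suppose that $\q\le(1-2\theta')T+w$ on
$\h\cap H^{1/2}$, for some $\theta'>0$ and a function $0\le w\lesssim c^2$.
The triangle inequality for the seminorms defined by $\q$, $T$ and $w$ then
gives
\begin{equation}\label{eq:transfer}
 \q[\xi]\le(1-\theta')T[\xi]
 +C_{\theta'}\bigl(w[\xi]+\norm{\Lambda^\perp\xi}_+^2\bigr)
 \qquad(\xi\in H^{1/2}).
\end{equation}
Also $Y\lesssim T+c^2z$ by \eqref{eq:Y} and \eqref{eq:product}. It therefore
suffices to prove $(T-\q)[u]\ge C^{-1}T[u]-Cc^2z[u]$ for
$u\in\h\cap H^{1/2}$.

Let $\vartheta>0$ be small. Choose functions $\chi_1,\chi_2$ of $z$ with
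$\chi_1^2+\chi_2^2=1$, supported in $\{z\ge\vartheta\}$ and
$\{z\le2\vartheta\}$ respectively, and with
$|\nabla\chi_i|\lesssim c\one_{\{z\ge\vartheta\}}$. Let $\mathcal R$ denote
any term bounded by $C_\vartheta c^2z[u]$. Because $D_0$ is of first order,
$(T-\q)[u]=\sum_i(T-\q)[\chi_iu]$.

\smallskip\noindent\textit{The region of large $z$.}\quad
By (A4), we may use \eqref{eq:transfer} with $\theta'=\theta/2$ and $w=Cc^2$.
With Lemma~\ref{lem:comm} this gives
$\q[\chi_1u]\le(1-\theta/2)T[\chi_1u]+\mathcal R$.

\smallskip\noindent\textit{The region of small $z$.}\quad
We claim that $\q[\chi_2u]\le C\vartheta T[u]+\mathcal R$. For the term $Y$
this follows from \eqref{eq:Y} and \eqref{eq:product}.

By \eqref{eq:Y}, $Y\one_{\{z\le2\vartheta\}}$ has $D_0$-bound at most
$C\vartheta$. For small $\vartheta$, the operator
$D_0-W\one_{\{z\le2\vartheta\}}$ is thus self-adjoint on $H^1$. Consequently
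every $\zeta\in\operatorname{dom}D$ supported in $\{z\le2\vartheta\}$ lies in
$H^1$, with $\norm{D_0\zeta}\lesssim\norm{D\zeta}$.

Let $u_t=e^{-t|D|}u$ and $\xi_t=\Lambda_0^\perp\chi_2u_t$. For $t>0$ one has
$\partial_t\xi_t=\mathcal A\xi_t+Ju_t$, where
\[
 \mathcal A=\Lambda_0^\perp(|D_0|+\Ws)\Lambda_0^\perp,\qquad
 J=\Lambda_0^\perp\bigl(\Ws\Lambda_0\chi_2+\Wr\chi_2+[D_0,\chi_2]\bigr).
\]
On the range of $\Lambda_0^\perp$ we have $\mathcal A\ge\theta|D_0|$, so
$\xi_0=-\int_0^\infty e^{-t\mathcal A}Ju_t\dd t$. Since
$\int_0^\infty\mathcal Ae^{-2t\mathcal A}\dd t=1/2$, duality and Plancherel's
theorem give
\[
 \theta\norm{\xi_0}_+^2\le\frac12\int_0^\infty\norm{Ju_t}^2\dd t
 =\frac1{4\pi}\int\norm{J\Res_su}^2\dd s.
\]
Put $f=z\chi_2$. By \eqref{eq:W}, \eqref{eq:Y} and Lemma~\ref{lem:comm},
$\norm{J\zeta}\le C\norm{Df\zeta}+C_\vartheta c^2\norm{z^{1/2}\zeta}$ on
$\operatorname{dom}D$. Moreover
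$Df\Res_su=D\Res_sfu+D\Res_s[D,f]\Res_su$, with $\norm{D\Res_s}\le1$. Using
\eqref{eq:resolvent}, the spectral theorem and \eqref{eq:product}, we obtain
\[
 \norm{\xi_0}_+^2\lesssim\int\norm{D\Res_sfu}^2\dd s+\mathcal R
 =\pi|D|[fu]+\mathcal R\lesssim\vartheta^2T[u]+\mathcal R.
\]
This proves the claim.

Finally, $u=\sum_i\chi_i(\chi_iu)$ and \eqref{eq:product} give
$T[u]\le4\sum_iT[\chi_iu]+\mathcal R$. Hence
$(T-\q)[u]\ge(\theta/8-C\vartheta)T[u]-\mathcal R$, and we fix $\vartheta$
small.
\end{proof}

\section{Variational framework and local energy}\label{sec:var}

We work on the fermionic Fock space over $\h$, with $H=\bigoplus_NH_N$ and
number operator $\N$. For a function $w$, $\dG(w)$ is the form of
$\sum_iw(x_i)$. The one-particle density of a vector $\xi$ is $\rho_\xi$, and
$\D[\sigma]=\frac12\int\sigma U_\sigma$. For a probability density $\eta$,
we abbreviate $\int w\eta$ by $w(\eta)$.

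\subsection{Adding an electron}\label{sec:add}

Let $\Psi$ be a normalized $N$-particle vector in the form domain, let
$\xi\in\h\cap H^{1/2}$, and let $\ann$ annihilate $\xi$. Then
\begin{equation}\label{eq:sumrule}
 H[\ann^*\Psi]\le\norm\xi^2H[\Psi]+H[\ann\Psi]
 -2\operatorname{Re}\langle\ann^*\ann\Psi,H\Psi\rangle
 +(D_0-c^2-V+U_{\rho_\Psi})[\xi].
\end{equation}
To see this, expand the anticommutator $\{\ann,[H,\ann^*]\}$. Its
expectation is the last term of \eqref{eq:sumrule} minus an exchange term,
which is nonnegative because the Coulomb kernel is positive definite. A
constant may be added to $H$. A one-body potential may also be added, and it
then appears in the last term.

Take $\xi_n=\Lambda(n^{-3/2}\zeta(\cdot/n))$, where
$\zeta\in C_c^\infty(\R^3\setminus\{0\})$ is normalized and
$\beta\zeta=\zeta$. By Lemma~\ref{lem:upper}, $\norm{\xi_n}\to1$,
$T[\xi_n]\to0$, and $\xi_n\rightharpoonup0$ in $H^{1/2}$. So $\ann\Psi\to0$
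in the form norm, and the last term of \eqref{eq:sumrule} is at most $o(1)$
by Kato's inequality. This proves $E_{N+1}\le E_N$.

\subsection{The local length}

Let $L_0$ be a large constant, to be fixed in terms of $\theta$, and let
$A>0$ satisfy $Ac^2\ge L_0^4$. Constants do not depend on $A$ unless this is
indicated. Put $d=\min_kr_k$ and
\[
 \ell(x)=\sup\{s>0:\nu(B(x,s))\le As^{-3}\},\qquad
 M=(1+A)^2\ell^{-4}+\ell^{-1}\ge\ell^{-2}.
\]
The function $\ell$ is $1$-Lipschitz. The open ball $B(x,\ell(x))$ contains
nuclear charge at most $A\ell(x)^{-3}$, and its closure contains at least
this charge. By (A1), $\nu(B(x,s))\le c^2s$ for $s\ge1/c$. Together with
$Z_k\ge1$ this gives
\begin{equation}\label{eq:ell}
 d\le\ell\le\max\{d,A^{1/3}\},\qquad c\ell^2\ge A^{1/2},\qquad c\ell\ge L_0.
\end{equation}
Thus $\ell$ is a weight. Since $\ell\ge d$, we also have
\begin{equation}\label{eq:volume}
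 \int_{\{\ell\le R\}}\ell^{-p}\le C_{p,R}K\qquad(0\le p<3).
\end{equation}

Let $\ell_k=\ell(R_k)$. Spread the charge $Z_k$ over $\{r_k<\ell_k/4\}$ with
density proportional to $r_k^{-3/2}$, and let $\tilde\nu$ be the sum of
these densities. Then $U_{\tilde\nu}\le c^2$. Define
\[
 \Vn=V-U_{\tilde\nu}=\sum_k\frac{Z_k}{r_k}\,\mathsf p(4r_k/\ell_k),\qquad
 \Vc=\min\{\Vn,c^2\},
\]
where $\mathsf p(t)=1-3t+2t^{3/2}>0$ for $t<1$, and $\mathsf p(t)=0$ for
$t\ge1$. A nucleus whose cloud meets $B(x,\ell(x)/2)$ lies in $B(x,\ell(x))$
and has $\ell_k\asymp\ell(x)$. Conversely, $r_k<\ell/8$ implies
$4r_k/\ell_k<4/7$. Using (A1) for the distant nuclei in $z$, and H\"older's
inequality for the last bound, we find
\begin{equation}\label{eq:Vn}
 Y\le\sum_{r_k<\ell/8}\frac{Z_k}{r_k}\lesssim\Vn\le Y+\Vc,\qquad
 c^2z\lesssim\Vc+\ell^{-2},\qquad\Vn^{3/2}\lesssim A^{1/2}\tilde\nu.
\end{equation}
Let $\eta_x$ be the uniform probability density on $B(x,\ell(x)/8)$. By
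Minkowski's inequality,
\begin{equation}\label{eq:Vnav}
 \Vn(\eta_x)\lesssim M(x),\qquad\Vn^{5/2}(\eta_x)\lesssim M(x)^2\ell(x)^{-2},
 \qquad\Vn=0\text{ on }\{\ell\ge2A^{1/3}\}.
\end{equation}

We call a bounded weight $\chi$ \emph{slow} if $|\nabla\chi|\le40\chi/\ell$.
The main example is
\[
 \chi_y(x)=\Bigl(\frac{\ell(x)\ell(y)}{(\ell(y)+|x-y|)^2}\Bigr)^{10}.
\]
From $\ell(x)\le\ell(y)+|x-y|$ one sees that $\chi_y\ell^{p/2}$ is slow for
$0\le p\le4$, and that
\begin{equation}\label{eq:chiy}
 \int\chi_y^2\ell^p\lesssim\ell(y)^{p+3}\qquad(|p|\le10).
\end{equation}

\subsection{Screened ground states}

We consider perturbed Hamiltonians
\begin{equation}\label{eq:Hprime}
 H'=H+\dG(U_\sigma+b-\mu),\qquad b=b_0\min\{\ell,1\}^4+\eps\ell,
\end{equation}
with $b_0,\eps\ge0$ and $\mu\in\{0,1\}$. Here $\sigma$ is bounded and
compactly supported, and its negative part satisfies $\sigma_-\le\ell^{-4}$
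and $U_{\sigma_-}\le c^2$. Assume that $H'$ is bounded below on Fock space,
and put $X=H'-\inf\operatorname{spec}H'\ge0$. Introduce the form-valued
functions
\[
 \U(x)=\dG(v_x)+U_{\sigma_+}(x),\qquad\Phi=V+U_{\sigma_-}-\U,\qquad
 G(x)=\U(x)-\U(\eta_x).
\]
Thus $\Phi$ is the screened potential. By Newton's theorem, $G(x)$ is at
least half the contribution to $\U(x)$ of the sources in $B(x,\ell(x)/24)$.

A \emph{level} is a function $m=L(M+\mu+\eps'\ell)$ with $L\ge L_0$ and
$\eps'\in\{0,\eps\}$. We say that $H'$ is \emph{screened at level $m$} if
\begin{equation}\label{eq:screened}
 \Phi(\eta_x)\le m(x)+\tfrac12X\qquad\text{for all }x\in\R^3.
\end{equation}
Assume this throughout the subsection. No constant below depends on $L$,
$b_0$ or $\eps$.

From \eqref{eq:screened} and \eqref{eq:Vn} we get
$X-\Phi+Y\ge X/2+G-C(m+\Vc)$. Trivially, $X-\Phi+Y\ge X+\U-2c^2$. Let
$\gamma=m/(m+c^2)$, and combine these bounds with coefficients $1-\gamma/2$
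and $\gamma/2$. The result is
\begin{equation}\label{eq:lower}
 X-\Phi+Y\ge\tfrac12(X+G+\gamma\U)-C(m+\Vc).
\end{equation}

Let $\Psi$ be a normalized $N$-particle vector with $X\Psi=0$. We call such
a vector an \emph{absolute ground state}. Put $\rho=\rho_\Psi$, and regard
$u(x)=\sqrt N\,\Psi(x,\cdot)$ as a spinor with values in the
$(N-1)$-particle space, on which $X$, $\Phi$, $\U$ and $G$ act. Define
\[
 \e(x)=(X+G+\gamma\U+\Vn+b+m)(x)[u(x)],\qquad
 h=\frac1{c\ell}+\frac1{m\ell^2}\le\frac2{L_0}.
\]
All terms in $\e$ are nonnegative and integrable.

\begin{lemma}[Localization]\label{lem:loc}
Let $a$ be a bounded weight, $\lambda\ge1$, and $\chi$ a real function with
$|\chi|\le a$ and $|\nabla\chi|\le\lambda a/\ell$. Then
\[
 C^{-1}(T+Y)[\chi u]+(X-\Phi+Y+b-\mu)[\chi u]
 \le C\int\chi^2\Vc\,\rho+C\lambda^2\int a^2h\,\e.
\]
\end{lemma}
\begin{proof}
The form of $H'$ commutes with permutations, so the eigenvalue equation may
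be tested with $\Lambda\chi^2u=\chi^2u+\Xi_{\chi^2}u$. The last vector is
orthogonal to $\h$ in the first variable, and its pairing with
$(D-c^2-\mu+X)u$ vanishes. Since
$\operatorname{Re}\langle\chi^2u,D_0u\rangle=D_0[\chi u]$, we obtain
\[
 (D_0-c^2+X-\Phi+b-\mu)[\chi u]
 =-\operatorname{Re}\langle\Xi_{\chi^2}u,(W-\Phi+b)u\rangle.
\]
Apply Lemma~\ref{lem:potential}(b), with $g=2\lambda a^2/\ell$, to $W$ and
to each Coulomb source in $\Phi$, keeping the other electrons fixed. Note
that $v_y^\sharp\lesssim v_y\one_{\{|x-y|<\ell/24\}}+v_y/(c\ell)$. Apply part
(a) to $\min\{b,n\}$, with $g_1=4b/\ell$, and let $n\to\infty$. The right
side is then bounded by
\[
 C\lambda\int a^2\Bigl(\frac{\Vn+G}{c\ell}+\frac{\U+b}{(c\ell)^2}
 +\frac1{\ell^2}\Bigr)[u(x)]\dd x\lesssim\lambda\int a^2h\,\e,
\]
because $(c\ell)^{-2}\gamma^{-1}\le h$. On the left use
Proposition~\ref{prop:coercive}, \eqref{eq:Vn}, and
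$\norm{\Lambda^\perp\chi u}_+\lesssim\lambda\norm{au/\ell}$.
\end{proof}

The Pauli principle enters through the inequality of Daubechies
\cite{Daubechies}: for $w\ge0$, the negative eigenvalues of $T-w$ sum to at
least $-C\int(w^{5/2}+c^{-3}w^4)$. For $|\zeta|\le1$ it gives
\begin{equation}\label{eq:LT}
 \int w\zeta^2\rho\le T[\zeta u]
 +C\int_{\operatorname{supp}\zeta}(w^{5/2}+c^{-3}w^4).
\end{equation}

\begin{proposition}[Local energy]\label{prop:local}
If $L_0$ is large enough, every slow weight $\chi$ satisfies
\begin{align}
 \int\chi^2\e&\lesssim\int_{\{b\le Cm\}}\chi^2m\rho+\int\chi^2\Vn^{5/2},
 \label{eq:local1}\\
 \int\chi^2\e&\lesssim\int_{\{b\le Cm\}}\chi^2m^2\ell^{-2}+\int\chi^2\Vn^{5/2}.
 \label{eq:local2}
\end{align}
In particular, $\int\chi_y^2\e\lesssim m(y)^2\ell(y)$ for all $y$.
\end{proposition}
\begin{proof}
Use Lemma~\ref{lem:loc} with $a=\chi$, together with \eqref{eq:lower} and
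$\Vn\le Y+\Vc$. For large $L_0$ the term containing $h$ is absorbed, and
\[
 T[\chi u]+\int\chi^2\e\lesssim\int\chi^2(m+\Vc)\rho.
\]
Where $b/m$ exceeds a large constant, the term $m\rho$ is absorbed too.

Cover $\R^3$ by balls $B_j=B(y_j,\ell(y_j)/200)$ whose doubles have bounded
overlap. Take cutoffs $\zeta_j$, equal to one on $B_j$ and supported in
$2B_j$, with $|\nabla\zeta_j|\lesssim1/\ell$. By \eqref{eq:product} for
$f=(\chi(y_j)\zeta_j/\chi)_j$,
\[
 \sum_j\chi(y_j)^2T[\zeta_ju]\lesssim T[\chi u]+\int\chi^2\ell^{-2}\rho.
\]
Applying \eqref{eq:LT} to each $\zeta_j$, with $w=\Vc/t$, yields
\[
 \int\chi^2\Vc\,\rho\le Ct\Bigl(T[\chi u]+\int\chi^2\e\Bigr)
 +C_t\int\chi^2\Vn^{5/2}.
\]
A small $t$ proves \eqref{eq:local1}.

Let $n_j=\int_{2B_j}\rho$. By Jensen's inequality,
$\int_{2B_j}G[u]\gtrsim(n_j^2-n_j)/\ell(y_j)$. Since $m\ell\ge1$, it follows
that $m(y_j)n_j\le t\int_{2B_j}\e+C_tm(y_j)^2\ell(y_j)$ for $0<t<1$.
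Inserting this in \eqref{eq:local1} proves \eqref{eq:local2}. The last
assertion follows from \eqref{eq:Vnav} and \eqref{eq:chiy}.
\end{proof}

\begin{lemma}[Energy of a density fluctuation]\label{lem:double}
Let $f$ be real, bounded and Lipschitz, with $|\nabla f|\le g$ for a bounded
weight $g$. Then $S=\sum_i(\Lambda f\Lambda)_i$ satisfies
\[
 X[S\Psi]\lesssim\int g^2(m^{-1}+c^{-2})\,\e.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:comm}, $S$ preserves the $N$-particle form domain. The
eigenvalue equation gives
$X[S\Psi]=H'[S\Psi]-\operatorname{Re}\langle H'\Psi,S^2\Psi\rangle$. Write
$D_0=D+W$. A one-body or pair term $w$ of $H'$ contributes
\begin{equation}\label{eq:doubleterm}
 w[S'\Psi]-\operatorname{Re}\langle w\Psi,S'^2\Psi\rangle,
\end{equation}
where $S'$ is the part of $S$ acting on the same one or two variables.
Constants contribute nothing.

For $w=D$, use $D[\Lambda fu]=D[fu]-D[\Lambda^\perp fu]$ and
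$\operatorname{Re}\langle Du,f^2u\rangle=D[fu]$. The sum over the electrons
equals $-\operatorname{Re}\langle[D,f]u,\Lambda^\perp fu\rangle$, which is at
most $C\int g^2\rho$.

For a multiplication operator $w$, write $S'=F+\Xi$ on the no-pair space,
where $F$ and $\Xi$ are the sums of $f$ and $\Xi_f$ over the variables
involved. Then \eqref{eq:doubleterm} equals
\[
 w[\Xi\Psi]-\operatorname{Re}\langle w\Psi,([\Xi,F]+\Xi^2)\Psi\rangle.
\]
In each variable, $|w|$ is bounded by a superposition $\bar w$ of weights and
functions $v_y$. Weighted Cauchy--Schwarz and Lemma~\ref{lem:comm} bound the
expression by $Cc^{-2}\sum_i\bar w[g(x_i)\Psi]$, summed over the variables
involved. For example, for $w=|x_1-x_2|^{-1}$,
\begin{align*}
 |\langle w\Psi,(\Xi_f)_1(\Xi_f)_2\Psi\rangle|
 &\le\norm{w^{1/2}g(x_1)\Psi}\,
 \norm{w^{1/2}g(x_1)^{-1}(\Xi_f)_1(\Xi_f)_2\Psi}\\
 &\lesssim c^{-2}\norm{w^{1/2}g(x_1)\Psi}\,\norm{w^{1/2}g(x_2)\Psi}.
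\end{align*}
Altogether, $X[S\Psi]\lesssim c^{-2}(c^2+V+b+\U)[gu]$. Finally,
$V\lesssim c^2+\Vn$ and $c^{-2}=(m^{-1}+c^{-2})\gamma$.
\end{proof}

\subsection{Coupling to classical charges}

We now construct screened Hamiltonians. The energy in the presence of a
classical negative charge density $\sigma$ is
\[
 H(\sigma)=H+\dG(U_\sigma)-\int V\sigma+\D[\sigma].
\]
Let $\eps>0$, and let $m$ be a level with $\inf m>0$. A fluid density
$\tau\ge0$ is given the cost
\[
 \Cost_m(\tau)=\int(m+\Vn)\tau+\frac35\int\tau^{5/3}.
\]
We also allow bounded, compactly supported probe densities $\sigma_t$,
depending linearly on a parameter $t$ in a bounded open finite-dimensional
cube. We require $|\sigma_t|\le\ell^{-4}$ and $U_{|\sigma_t|}\le c^2$. Their
cost $\mathcal P(t)\ge0$ is continuous and tends to infinity at the boundary
of the cube. The probes may also be absent. For normalized $\Psi$, set
\begin{equation}\label{eq:F}
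 \F(\Psi,\tau,t)=\bigl(H(\tau+\sigma_t)+\dG(b)-\mu(\N-Z)\bigr)[\Psi]
 +\Cost_m(\tau)+\mathcal P(t).
\end{equation}

\begin{lemma}\label{lem:fluid}
The functional $\F$ has a minimizer in which $\Psi$ is an absolute ground
state of \eqref{eq:Hprime} with $\sigma=\tau+\sigma_t$. Put
\[
 \varphi=V-U_{\rho+\sigma},\qquad
 \hat\varphi=\varphi-\Vn=U_{\tilde\nu-\rho-\sigma}.
\]
Then $\tau=(\hat\varphi-m)_+^{3/2}$ and $\hat\varphi\lesssim m$. Moreover,
$H'$ is screened at level $Cm$. The constants do not depend on $L$, $b_0$,
$\eps$ or the probes.
\end{lemma}
\begin{proof}
The one-body operator is bounded below by $\theta|D_0|+\eps\ell-Cc^2$, whose
eigenvalues tend to infinity. By the Pauli principle, the second
quantization of that operator is bounded below and has compact resolvent.
The terms $\int\rho U_\tau$ and $\D$ are nonnegative. The remaining terms in
$\tau$ are $\int(m-U_{\tilde\nu})\tau+\frac35\int\tau^{5/3}$, where
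$U_{\tilde\nu}$ is bounded and vanishes at infinity. Along a suitable
minimizing sequence, $\Psi$ therefore converges in norm, $t$ converges in
the open cube, and $\tau$ converges weakly in $L^{5/3}$ with bounded mass.
Then $U_\tau$ converges pointwise and boundedly, and lower semicontinuity
gives a minimizer. Since $H'$ commutes with $\N$, we may choose $\Psi$ with
a definite particle number.

Variation of $\tau$ gives the stated formula, so $\tau$ is bounded and
compactly supported. On $B=B(x,\ell(x)/2)$, the function
\[
 w=\hat\varphi-U_{(\tilde\nu+|\sigma_t|)\one_B}-\sup_Bm
\]
satisfies $\Delta w\ge4\pi w_+^{3/2}$. The Keller--Osserman comparison with
$Cr^4(r^2-|\cdot-x|^2)^{-4}$, $r=\ell(x)/2$, gives
$w(x)\lesssim\ell(x)^{-4}$. The subtracted potential is at most $CM(x)$.
Hence $\hat\varphi\lesssim m$ and $\tau\lesssim m^{3/2}$.

Finally, compare the minimizer with $(\xi,\tau+2\eta_x,t)$ for an arbitrary
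normalized $\xi$. This gives
\[
 2\Phi(\eta_x)[\xi]\le X[\xi]+4\D[\eta_x]+\Cost_m(\tau+2\eta_x)-\Cost_m(\tau)
 \le X[\xi]+Cm(x).\qedhere
\]
\end{proof}

\section{Universal exterior estimates}\label{sec:ext}

Let $H^\eps=H+\eps\,\dG(\ell)$ and $E^\eps=\inf\operatorname{spec}H^\eps$.
For $\eps>0$ this operator has an absolute ground state.

\subsection{The Sommerfeld bound as an operator inequality}

\begin{proposition}\label{prop:sommerfeld}
If $L_0$ is large enough, there is $L_1\ge L_0$, depending only on $\theta$,
with the following property. For $\eps>0$ and $m_\eps=L_1(M+\eps\ell)$,
\begin{equation}\label{eq:nofluid}
 H(\sigma)+\eps\,\dG(\ell)+\Cost_{m_\eps}(\sigma)\ge E^\eps
\end{equation}
for all bounded, compactly supported $\sigma\ge0$. For all sufficiently
small $\eps>0$, the operator $H^\eps$ is screened at level $C_AM$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:fluid} without probes, with $b=\eps\ell$, $\mu=0$ and
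$m=m_\eps$. We show that $\tau=0$. Otherwise there is a point $y$ with
$\hat\varphi(y)>m(y)$. Until we reach a contradiction, $\ell$, $M$ and $m$
denote the values at $y$. We have
\begin{equation}\label{eq:aty}
 U_{\rho+\tau}(y)\le c^2,\qquad\int_{B(y,\ell/4)}(\rho+\tau)\lesssim m\ell.
\end{equation}
The first bound holds because $\hat\varphi(y)>0$. For the second, use
Newton's theorem to compare $\hat\varphi(y)$ with the mean of $\hat\varphi$
on $\partial B(y,\ell/2)$, which is at most $Cm$.

\smallskip\noindent\textit{Trial orbitals.}\quad
Let $\zeta$ be a real normalized function supported in $B(y,\ell/8)$ and
radial about $y$, with $|\zeta|+\ell|\nabla\zeta|\lesssim\ell^{-3/2}$. Fix a
unit spinor $\mathbf e$ with $\beta\mathbf e=\mathbf e$. For a small
$\vartheta>0$ and $|p|^2\le\vartheta m$, put
$\xi=\zeta e^{ip\cdot x}\mathbf e$ and $\xi'=\Lambda^\perp\xi$. We claim that
\begin{equation}\label{eq:trial}
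 (D_0-c^2+b-\varphi)[\Lambda\xi]\le-m/2.
\end{equation}
Lemma~\ref{lem:upper}, \eqref{eq:Vn} and \eqref{eq:Vnav} give
$\norm{\xi'}_+^2\lesssim\vartheta m+M$. Since $D_0-c^2\le T\le-\Delta/2$, and
$b[\Lambda\xi]\lesssim b(y)$ by Lemma~\ref{lem:comm},
\[
 (D_0-c^2+b)[\Lambda\xi]\lesssim(\vartheta+L_1^{-1})m.
\]
Newton's theorem gives $\hat\varphi[\xi]\ge m-CM$. Together with the upper
bound on $\hat\varphi$, this implies $|\hat\varphi|[\xi]\lesssim m$.

It remains to estimate $|\hat\varphi|[\xi']$. For $w\in\R^3$ let
$f=n_w^{1/2}$, so that $f\xi'=\Lambda^\perp f\xi+\Xi_f\xi$. By
\eqref{eq:kato} and Lemmas~\ref{lem:comm} and~\ref{lem:upper},
\begin{align*}
 c^2v_w[\xi']&\lesssim\int n_w\bigl(|\nabla\xi|^2+(\Vn+\ell^{-2})|\xi|^2\bigr)
 +\int n_w^3|\xi|^2\\
 &\lesssim(\vartheta m+M)\,v_w(y)+c\ell^{-2}\one_{\{|w-y|<\ell/4\}}.
\end{align*}
Here we used $n_w^3\le cv_w^2$ for $w$ near $y$, and the fact that the mean
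of $v_w/r_k$ over $B(y,\ell/8)$ is at most $Cv_w(y)/\ell$. Integrate against
$(\rho+\tau)(w)$, and use \eqref{eq:aty} and $U_{\tilde\nu}\le c^2$. We get
\[
 |\hat\varphi|[\xi']\lesssim(\vartheta+L_1^{-1}+L_0^{-1})m.
\]
As $\varphi\ge\hat\varphi$, Cauchy--Schwarz proves \eqref{eq:trial} for
small $\vartheta$ and large $L_0,L_1$. We now fix $\vartheta$ and $L_0$.

\smallskip\noindent\textit{Counting the orbitals.}\quad
Apply \eqref{eq:sumrule} to $X$ and the orbital $\Lambda\xi$. Since $X\ge0$
and $X\Psi=0$, \eqref{eq:trial} gives $X[\ann\Psi]\ge m/2$. Here
$\ann\Psi=\int\xi(x)^*u(x)\dd x$, because $\Lambda u=u$. Integrate over
$|p|^2\le\vartheta m$. By Plancherel's theorem and
Proposition~\ref{prop:local},
\[
 m^{5/2}\lesssim\int\zeta^2\e\lesssim m^2\ell^{-2}.
\]
The constants are independent of $L_1$, whereas $m\ell^4\ge L_1$. For large
$L_1$ this is a contradiction.

Thus $\tau=0$. This proves \eqref{eq:nofluid} and shows that $H^\eps$ is
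screened at level $Cm_\eps$. Choose $r\ge2(1+A)$ such that all nuclei lie in
$B(0,r/2)$. For small $\eps$, we have $m_\eps\lesssim M$ on $\{|x|\le4r\}$.
Expectations of $\Phi$ are subharmonic away from the nuclei and at most $V$.
So $\Phi(x)\le\Phi(\eta_x)\le C_A/r+X/2$ on $\{|x|=r\}$, and the maximum
principle gives
\begin{equation}\label{eq:far}
 \Phi(x)\le C_A/|x|+X/2\qquad(|x|\ge r).
\end{equation}
Averaging gives the screening inequality at level $C_AM$ for $|x|\ge4r$ too.
\end{proof}

\subsection{The number of outer electrons}

The next proof applies Lieb's multiplier \cite{Lieb} to the screened
potential. The decomposition of space follows the idea used in
\cite{OpenAI}.

\begin{proposition}\label{prop:outer}
Let $\eps\ge0$, and suppose that $H^\eps$ is screened at level $m=C_AM$.
Every absolute ground state of $H^\eps$ satisfies
\[
 N_{\rm out}:=\int\min\{\ell,1\}^4\rho\le C'_AK.
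\]
\end{proposition}
\begin{proof}
In this proof constants may depend on $A$. Let $j_0$ be the least integer
with $2^{j_0}\ge1+A$, and put $\Omega=\{d\ge2^{j_0+10}\}$. By
Proposition~\ref{prop:local}, the mass of $\rho$ in $B(y,\ell(y)/8)$ is at
most $CM(y)\ell(y)$. By \eqref{eq:volume}, the complement of $\Omega$
therefore contributes at most $CK$ to $N_{\rm out}$.

\smallskip\noindent\textit{A partition of $\Omega$ into at most $CK$
pieces.}\quad
Let $\mathcal S_{j_0-1}$ be the set of nuclei. For $j\ge j_0$, let
$\mathcal S_j$ be a maximal $2^j$-separated subset of $\mathcal S_{j-1}$.
Every nucleus is within $2^{j+1}$ of $\mathcal S_j$. If
$2^{j+10}\le d(x)<2^{j+11}$, assign $x$ to a pair $(R,j)$ with $R$ a nearest
point of $\mathcal S_j$. Then $2^{j+10}\le|x-R|\le2^{j+12}$.

Call $(R,j)$ crowded if another point of $\mathcal S_j$ is within $2^{j+22}$
of $R$. One of these two points is then missing from $\mathcal S_{j+23}$. By
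packing, the number of crowded pairs with a given $j$ is at most
$C(|\mathcal S_j|-|\mathcal S_{j+23}|)$. Their total number is thus at most
$CK$. Divide the points assigned to a crowded pair into boundedly many
pieces of diameter at most $2^j$.

For each $R$, group the uncrowded indices into maximal intervals
$j_1\le j\le j_2\le\infty$. The points assigned to one such interval form
one piece, and there are at most $CK$ of these pieces. With $r=2^{j_1+2}$
and $r'=2^{j_2+20}$, the piece lies in $\{256r\le|x-R|\le r'/256\}$, and
there is no nucleus in $\{r/2<|x-R|<2r'\}$.

\smallskip\noindent\textit{Repulsion within a piece.}\quad
We claim that for every piece $\Omega_i$ and every $x\in\Omega_i$,
\begin{equation}\label{eq:piece}
 X-\Phi(x)+\frac C{\ell(x)}\gtrsim
 \dG\Bigl(\frac{\one_{\Omega_i}}{\ell(x)+\ell(\cdot)}\Bigr).
\end{equation}
For the pieces of small diameter this follows from the term $G$ in
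\eqref{eq:lower}. For an annular piece, put $R=0$ and
\[
 k(x,w)=\frac1{|x-w|}-\frac{2r}{|x||w|}-\frac2{r'}\qquad(w\in\Omega_i).
\]
For normalized $\xi$, the function
$\Phi(x)[\xi]+\int_{\Omega_i}k(x,w)\rho_\xi(w)\dd w$ is subharmonic in
$\{r<|x|<r'\}$ and at most $V$. On the boundary spheres, $k\le0$ and
$\Phi(x)\le\Phi(\eta_x)\le C/|x|+X/2$. Hence this function is at most
$C/|x|+X[\xi]/2$ in the whole annulus. For $x,w\in\Omega_i$ one has
$k(x,w)\ge\frac12(|x|+|w|)^{-1}$ and $|x|\asymp\ell(x)$. This proves
\eqref{eq:piece}.

\smallskip\noindent\textit{The multiplier.}\quad
The weight $\chi=\min\{\ell^4,\ell^{1/2},n\}$ is slow, and
$\chi^2m\lesssim\min\{\ell,1\}^4$. By \eqref{eq:local1}, \eqref{eq:Vnav} and
\eqref{eq:volume}, $\int\chi^2\e\lesssim N_{\rm out}+K$ uniformly in $n$.
Lemma~\ref{lem:loc} then gives
\[
 \bigl(X-\Phi+Y+C(m+\Vc)\bigr)[\chi u]\lesssim N_{\rm out}+K.
\]
The integrand on the left is nonnegative by \eqref{eq:lower}. Restrict it to
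$\Omega$, insert \eqref{eq:piece}, and let $n\to\infty$, so that
$\chi^2\uparrow\ell$ there. After symmetrization, every pair of electrons in
the same piece contributes a fixed positive amount. With
$n_i=\int_{\Omega_i}\rho$, Jensen's inequality yields
\[
 \sum_i(n_i^2-n_i)\lesssim N_{\rm out}+K\lesssim\sum_in_i+K.
\]
There are at most $CK$ pieces, so Cauchy--Schwarz gives
$\sum_in_i\lesssim K$.
\end{proof}

\section{A nonlinear comparison with probe charges}\label{sec:comp}

This section uses positive constants $A,a_0,\delta,r_0\le1$ and $b_0\ge1$.
They will be fixed in this order, in terms of $\theta$ only. The first four
are small and the last is large. We assume $Ac^2\ge L_0^4$. Constants $C$
are independent of all five parameters, while constants in $O(\cdot)$ may
depend on $A$ and $\delta$.

\subsection{The probe charges}

Write $\ell_y=\ell(y)$. By Vitali's lemma there is a finite set
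$\mathcal Y\subset\{\ell\le1\}$ such that the balls $B(y,\delta^2\ell_y)$
cover $\{\ell\le1\}$ and the balls $B(y,\delta^2\ell_y/5)$ are disjoint. It
is nonempty by \eqref{eq:ell}. Let $\omega_y$ be the uniform probability
density on $B(y,\delta\ell_y)$. For $t\in(-\pi/2,\pi/2)^{\mathcal Y}$ put
\[
 q_y=\delta^7\ell_y^{9/2}t_y,\qquad\sigma_t=\sum_yq_y\omega_y,\qquad
 \mathcal P(t)=-\delta^7\sum_y\ell_y^{1/2}\log\cos t_y.
\]
At most $C\delta^{-3}$ of the densities $\omega_y$ overlap, so
\begin{equation}\label{eq:probe}
 |\sigma_t|\lesssim\delta\ell^{3/2}\one_{\{\ell\le2\}},\qquad
 U_{|\sigma_t|}\lesssim\delta\sum_k\frac1{\max\{r_k,1\}}\le\delta c^2.
\end{equation}
For small $\delta$ these probes are therefore allowed in \eqref{eq:F}.

Let $(\Psi,\tau,t)$ be the minimizer of Lemma~\ref{lem:fluid} for
\begin{equation}\label{eq:choice}
 \mu=1,\qquad b=b_0\min\{\ell,1\}^4+\eps\ell,\qquad m=2L_1(M+1),\qquad\eps>0.
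\end{equation}
For large $b_0$, the set $\{b\le Cm\}$ in \eqref{eq:local2} lies in
$\{\ell\le1\}$, where $m\lesssim\ell^{-4}$. Hence
\begin{equation}\label{eq:apriori}
 \int\chi_y^2\ell^p\e\lesssim\ell_y^{p-7}\quad(0\le p\le4),\qquad
 \int\chi_y^2\rho\lesssim\ell_y^{-3}\qquad(y\in\R^3).
\end{equation}

Stationarity in $q_y$ gives
\begin{equation}\label{eq:first}
 \varphi(\omega_y)=\partial_{q_y}\mathcal P=\ell_y^{-4}\tan t_y.
\end{equation}
Consequently $\partial_{q_y}^2\mathcal P
=\delta^{-7}\ell_y^{-1/2}(\ell_y^{-8}+\varphi(\omega_y)^2)$. Let
$\xi\perp\Psi$ be an $N$-particle vector in the form domain, and let
$r\in\R$. Replace $\Psi$ by the normalization of $\Psi+s\xi$, and $q_y$ by
$q_y+sr$. The coefficient of $s^2$ in $\F$ must be nonnegative:
\[
 X[\xi]-2r\operatorname{Re}\langle\xi,\Phi(\omega_y)\Psi\rangle
 +r^2\bigl(\D[\omega_y]+\tfrac12\partial_{q_y}^2\mathcal P\bigr)\ge0.
\]
Optimizing in $r$ gives the susceptibility bound
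\begin{equation}\label{eq:second}
 |\operatorname{Re}\langle\xi,\Phi(\omega_y)\Psi\rangle|
 \le O(\ell_y^{-1/4})\bigl(\ell_y^{-4}+|\varphi(\omega_y)|\bigr)X[\xi]^{1/2}.
\end{equation}

\subsection{A Thomas--Fermi inequality for the exact density}

\begin{lemma}\label{lem:TF}
Let $\delta\le A$ be small, and let $r_0$ be small in terms of $A$ and
$\delta$. If $y\in\mathcal Y$, $\ell_y\le2r_0$ and
$x\in B(y,\delta^2\ell_y)$, then
\[
 (\delta^2\ell_y)^{-3}\int_{B(y,3\delta^2\ell_y)}\rho\lesssim
 \bigl(\hat\varphi(\omega_y)_++\Vn(x)+\delta\ell_y^{-4}\bigr)^{3/2}.
\]
\end{lemma}
\begin{proof}
Let $B_y=B(y,4\delta^2\ell_y)$. Take a cutoff $0\le\zeta\le1$, supported in
$B_y$ and equal to one on $B(y,3\delta^2\ell_y)$, with
$|\nabla\zeta|\lesssim(\delta^2\ell_y)^{-1}$. Put $n=\int\zeta^2\rho$. We may
assume $n\ge\delta^8\ell_y^{-3}$, since otherwise the assertion is immediate.

\smallskip\noindent\textit{Freezing the potential.}\quad
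Let $V'$ be the potential of the part of $\nu+\sigma_-$ in $B(y,\ell_y/10)$.
For normalized $\xi$, the function
\[
 F=C\ell_y^{-4}+\tfrac12X[\xi]-\Phi[\xi]+V'
\]
is superharmonic in this ball. By the screening inequality, it is
nonnegative on $B(y,2\delta\ell_y)$ if $C$ is large. For $x'\in B_y$,
averaging over $B(x',(\delta+4\delta^2)\ell_y)$ gives
$F(x')\ge(1+4\delta)^{-3}F(\omega_y)$. Also $V'-Y\lesssim\Vc+\ell_y^{-2}$ on
$B_y$. For small $r_0$ we obtain the form inequality
\[
 \Phi-Y+1\le(1+4\delta)^{-3}\Phi(\omega_y)+X+C(\Vc+\delta\ell_y^{-4})
 \qquad\text{on }B_y.
\]
Insert it in Lemma~\ref{lem:loc}, with $\chi=\zeta$, $a=C\chi_y$ and
$\lambda=C\delta^{-2}$. By \eqref{eq:ell}, $h=O(\ell)$. Hence
\eqref{eq:apriori} gives
\begin{equation}\label{eq:TF1}
 C^{-1}T[\zeta u]\le(1+4\delta)^{-3}\Phi(\omega_y)[\zeta u]
 +C\int(\Vc+\delta\ell_y^{-4})\zeta^2\rho+O(\ell_y^{-6}).
\end{equation}

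\smallskip\noindent\textit{Removing the correlation.}\quad
Let $S=\sum_i(\Lambda\zeta^2\Lambda)_i$, so that $S[\Psi]=n$. Separating the
potential of the distinguished electron, we find
\[
 \Phi(\omega_y)[\zeta u]=n\varphi(\omega_y)
 +\operatorname{Re}\langle(S-n)\Psi,\Phi(\omega_y)\Psi\rangle
 +\operatorname{Re}\langle\Lambda\zeta^2u,U_{\omega_y}u\rangle.
\]
By Lemma~\ref{lem:comm} and \eqref{eq:apriori}, the last term is at most
$\norm{U_{\omega_y}}_\infty\norm{\chi_y^{-1}\Lambda\zeta^2u}\norm{\chi_yu}
=O(\ell_y^{-4})$. Since $m^{-1}+c^{-2}=O(\ell^4)$, Lemma~\ref{lem:double} with
$g=C\delta^{-2}\chi_y/\ell$ gives
\[
 X[(S-n)\Psi]=X[S\Psi]=O(\ell_y^{-5}).
\]
By \eqref{eq:second}, the middle term is therefore
$O(\ell_y^{-11/4})(\ell_y^{-4}+|\varphi(\omega_y)|)$. As $11/4<3$, it is at
most $\delta n(\ell_y^{-4}+|\varphi(\omega_y)|)$ for small $r_0$. Likewise
$O(\ell_y^{-6})\le\delta n\ell_y^{-4}$. Thus \eqref{eq:TF1} becomes
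\begin{equation}\label{eq:TF2}
 T[\zeta u]\lesssim\int w\zeta^2\rho,\qquad
 w=\varphi(\omega_y)_++\Vc+\delta\ell_y^{-4}.
\end{equation}

\smallskip\noindent\textit{The Pauli principle.}\quad
By \eqref{eq:ell}, $\delta\ell_y^{-4}\le c^2$, and $\delta\ell_y\ge1/c$ for
small $r_0$. So $w\lesssim c^2$ by (A1). Let $\bar w^{5/2}$ be the mean of
$w^{5/2}$ over $B_y$. Applying \eqref{eq:LT} to a large multiple of $w$, we
deduce from \eqref{eq:TF2} that $T[\zeta u]\lesssim|B_y|\bar w^{5/2}$.
Applying it to the constant $\bar w$ then gives $n\lesssim|B_y|\bar w^{3/2}$.

Since $\varphi=\hat\varphi+\Vn$, it remains to show that the normalized
$L^{5/2}$ norms of $\Vn$ on $B_y$ and on $B(y,\delta\ell_y)$ are at most
$C(\Vn(x)+\delta\ell_y^{-4})$. We treat the summands of $\Vn$ separately. If
$r_k(x)\le\ell_k/8$, the mean of $r_k^{-5/2}$ over any ball containing $x$ is
at most $Cr_k(x)^{-5/2}$. These summands thus contribute at most $C\Vn(x)$.
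Every other summand has Lipschitz constant at most $CZ_k\ell_y^{-2}$ on the
two balls, and the charges which contribute add up to at most $\ell_y^{-3}$.
\end{proof}

Let $\tilde\rho$ be obtained by spreading the mass $\rho(w)\dd w$ uniformly
over $B(w,\delta^2\ell(w))$, and put
\[
 \tilde\varphi=U_{\tilde\nu-\tilde\rho-\sigma}\ge\hat\varphi.
\]
This function is continuous and vanishes at infinity.

\begin{lemma}\label{lem:pointwise}
With $\delta,r_0$ as in Lemma~\ref{lem:TF} and $b_0$ sufficiently large,
\begin{equation}\label{eq:pointwise}
 \tilde\rho\lesssim\tilde\varphi_+^{3/2}+A^{1/2}\tilde\nu+\delta^{1/2}\ell^{-6}
 \qquad\text{on }\R^3.
\end{equation}
\end{lemma}
\begin{proof}
Since $b\rho\le\e$, \eqref{eq:apriori} gives
$\tilde\rho\lesssim\delta^{-6}\ell^{-10}/b$. For $b_0\ge(\delta r_0)^{-8}$,
this is at most $\delta^2\ell^{-6}$ on $\{\ell\ge r_0\}$.

If $\ell(x)<r_0$, choose $y\in\mathcal Y$ with $x\in B(y,\delta^2\ell_y)$.
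Lemma~\ref{lem:TF} and \eqref{eq:Vn} give
\begin{equation}\label{eq:rough}
 \tilde\rho(x)\lesssim\hat\varphi(\omega_y)_+^{3/2}+A^{1/2}\tilde\nu(x)
 +\delta^{3/2}\ell(x)^{-6}.
\end{equation}
As $\hat\varphi\lesssim m$, we conclude that
$\tilde\rho\lesssim\ell^{-6}+\tilde\nu$ everywhere. On $B=B(y,\ell_y/4)$ we
therefore have $|\Delta\tilde\varphi|\lesssim\ell_y^{-6}+\tilde\nu$. The
normalized $L^{9/5}(B)$ norm of the right side is at most $C\ell_y^{-6}$.
Moreover, Newton's theorem and \eqref{eq:apriori} give, for $x'\in B$,
\[
 \tilde\varphi(x')\le\tilde\varphi(\eta_{x'})+C\ell_y^{-4}
 \le\hat\varphi(\eta_{x'})+C\ell_y^{-4}\lesssim\ell_y^{-4}.
\]

Split $\tilde\varphi$ into the potential of its sources in $B$ and a function
harmonic in $B$. The first part is bounded by $C\ell_y^{-4}$. By the
embedding $W^{2,9/5}\subset C^{1/3}$, its oscillation on $B(y,\delta\ell_y)$
is at most $C\delta^{1/3}\ell_y^{-4}$. The second part is bounded above by
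$C\ell_y^{-4}$. By Harnack's inequality, its oscillation there is at most
$C\delta(\ell_y^{-4}+|\tilde\varphi(x)|)$. For small $\delta$ it follows that
\[
 \hat\varphi(\omega_y)\le\tilde\varphi(\omega_y)
 \le2\tilde\varphi(x)_++C\delta^{1/3}\ell_y^{-4}.
\]
Insert this in \eqref{eq:rough}.
\end{proof}

\subsection{Positivity of the mean potential}

\begin{proposition}\label{prop:positive}
The parameters $A,\delta,r_0,b_0$ can be chosen, depending only on $\theta$,
so that the minimizer has $t_y>0$ for all $y\in\mathcal Y$ and electron
number $N<Z$.
\end{proposition}
\begin{proof}
Fix $A$ so small that the coefficient of $\tilde\nu$ in
\eqref{eq:pointwise}, including the implicit constant, is at most $1/2$.

\smallskip\noindent\textit{A subsolution.}\quad
Call the nucleus $k$ dominant if $\nu(B(R_k,\ell_k/8))\ge c_1A\ell_k^{-3}$,
where $c_1$ is a small absolute constant. For every $x$ there is a dominant
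nucleus with $r_k(x)+\ell_k\lesssim\ell(x)$. To see this, let $y$ minimize
$\ell(y)+|x-y|/2$. The minimum is at most $\ell(x)$. On the closed ball of
radius $\ell_y$ about $y$ one has $\ell_y/2\le\ell\le2\ell_y$, and this ball
contains charge at least $A\ell_y^{-3}$. Divide it into boundedly many sets
of diameter less than $\ell_y/16$. Any nucleus in the set of largest charge
is dominant.

Define
\[
 \psi_k=\bigl(r_k^2+(\ell_k/32)^2\bigr)^{-2},\qquad
 \psi=\max_{k\text{ dominant}}\psi_k.
\]
The preceding observation and $\ell\le r_k+\ell_k$ give
$\psi\asymp\ell^{-4}$. In three dimensions,
\[
 \Delta(r^2+s^2)^{-2}=12(r^2-s^2)(r^2+s^2)^{-4}.
\]
Hence $\Delta\psi_k\ge\psi_k^{3/2}$ for $r_k\ge\ell_k/16$. If $k$ is dominant,
then $\tilde\nu\gtrsim A\ell_k^{-6}$ on $\{r_k<\ell_k/16\}$, since this ball
lies in the cloud of every nucleus in $B(R_k,\ell_k/8)$. A maximum of
subsolutions is a subsolution, so in distributions
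\begin{equation}\label{eq:sub}
 \Delta\psi\ge\psi^{3/2}-CA^{-1}\tilde\nu.
\end{equation}

\smallskip\noindent\textit{The comparison.}\quad
Let $a_0$ be so small that $a_0\psi\le m$. On the open set
$\{\tilde\varphi<a_0\psi\}$ we have $\hat\varphi<m$, and so $\tau=0$. By
\eqref{eq:pointwise} and \eqref{eq:probe}, on this set
\[
 \Delta\tilde\varphi=4\pi(\tilde\rho+\sigma_t-\tilde\nu)
 \le C(a_0^{3/2}+\delta^{1/2})\psi^{3/2}-2\pi\tilde\nu.
\]
Choose first $a_0$ and then $\delta$ small. By \eqref{eq:sub}, the right side
is then at most $a_0\Delta\psi$. Thus $a_0\psi-\tilde\varphi$ is subharmonic
wherever it is positive. It is continuous and vanishes at infinity, so
\begin{equation}\label{eq:positive}
 \tilde\varphi\ge a_0\psi\gtrsim a_0\ell^{-4}\qquad\text{on }\R^3.
\end{equation}

\smallskip\noindent\textit{The signs.}\quad
We have $|\Delta U_{\omega_y}|\lesssim(\delta\ell_y)^{-3}$. So
$U_{\omega_y}(w)$ exceeds its mean over $B(w,\delta^2\ell(w))$ by at most
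$C\delta/\ell_y$, and the two agree unless $|w-y|<2\delta\ell_y$. With
\eqref{eq:apriori} this gives
\[
 \varphi(\omega_y)\ge\hat\varphi(\omega_y)
 \ge\tilde\varphi(\omega_y)-C\delta\ell_y^{-4}>0,
\]
provided $\delta/a_0$ is small. Hence $t_y>0$ by \eqref{eq:first}, and so
$\int\sigma>0$. The mean of $|x|\tilde\varphi(x)$ over large spheres tends to
$Z-N-\int\sigma$. This limit is nonnegative by \eqref{eq:positive}, so $N<Z$.
\end{proof}

\section{The excess-charge estimate}\label{sec:charge}

Let $A_0$ be the value of $A$ fixed in Proposition~\ref{prop:positive}, and
put $c_*=L_0^2A_0^{-1/2}$. We take $A=A_0$ if $c\ge c_*$, and $A=L_0^4$ if
$c<c_*$. In both cases $Ac^2\ge L_0^4$. From now on all constants again
depend only on $\theta$.

\subsection{Removing the classical charges}

\begin{proposition}\label{prop:number}
If $c\ge c_*$, then for all sufficiently small $\eps>0$,
\begin{equation}\label{eq:number}
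 \boxed{\,\N\le Z+CK+(H^\eps-E^\eps)+b_0\,\dG\bigl(\min\{\ell,1\}^4\bigr).\,}
\end{equation}
\end{proposition}
\begin{proof}
Consider the minimizer of Section~\ref{sec:comp}. By
Proposition~\ref{prop:positive}, $\sigma=\tau+\sigma_t\ge0$ and $N<Z$. Thus
\eqref{eq:nofluid} applies, and
\[
 \min\F\ge E^\eps-\Cost_{m_\eps}(\tau+\sigma_t)+\Cost_m(\tau).
\]
Since $\hat\varphi\le U_{\tilde\nu}$ and $m\ge1$, the support of $\sigma$
lies in a compact set independent of $\eps$. On it, $m_\eps\le m/2$ for
small $\eps$. By $\tau\lesssim m^{3/2}$, \eqref{eq:probe}, \eqref{eq:Vnav}
and \eqref{eq:volume},
\begin{equation}\label{eq:probecost}
 \Cost_{m_\eps}(\tau+\sigma_t)-\Cost_{m_\eps}(\tau)
 \lesssim\int(m+\Vn)\sigma_t\lesssim\int_{\{\ell\le3\}}\ell^{-5/2}\lesssim K.
\end{equation}
Therefore
\begin{equation}\label{eq:Flower}
 \min\F\ge E^\eps-CK+\frac12\int m\tau.
\end{equation}
On the other hand, $\min\F\le\F(\xi,0,0)$ for every normalized $\xi$. This
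proves \eqref{eq:number}.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For small $\eps>0$, let $\Psi_\eps$ be an absolute ground state of $H^\eps$,
with $N_\eps$ electrons. Propositions~\ref{prop:sommerfeld}
and~\ref{prop:outer} give $N_{\rm out}\lesssim K$ for this state. If
$c\ge c_*$, then \eqref{eq:number} gives $N_\eps\le Z+CK$. If $c<c_*$, then
$\ell\ge L_0/c_*$ everywhere, and $N_\eps\lesssim N_{\rm out}\lesssim K$. In
both cases $N_\eps\le N_*:=\lfloor Z+CK\rfloor$, and so
\[
 E^\eps\ge E_{N_\eps}\ge E_{N_*}.
\]

By Lemma~\ref{lem:comm}, Slater determinants of functions in
$\Lambda C_c^\infty$ have finite expectation of $\dG(\ell)$. They span a form
core for each $H_N$. Hence $E^\eps\to\inf_NE_N$ as $\eps\downarrow0$, and
therefore $E_N=E_{N_*}$ for all $N\ge N_*$. This excludes $E_N<E_{N-1}$ for
$N>N_*$.

Suppose finally that $N\ge N_*$ and that $E_N$ is an eigenvalue. A normalized
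eigenvector is an absolute ground state of $H$. Since $E^\eps$ has a finite
limit, the screening inequality at level $C_AM$ passes to $\eps=0$ on the
form core, and hence on the form domain. For $c\ge c_*$, so does
\eqref{eq:number}. The first paragraph then applies with $\eps=0$ and gives
$N\le Z+CK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
If $c<c_*$, then $Z$ and $N_*$ are bounded. By (A4), $E_{N_*}\ge-C$, while
$E_n\le0$.

Let $c\ge c_*$ and $R_1=0$. Take the expectation of \eqref{eq:far} in
$\Psi_\eps$ and average over large spheres. This gives $Z-N_\eps\le C$, and
so
\[
 \min\F\le\F(\Psi_\eps,0,0)\le E^\eps+C.
\]
By \eqref{eq:Flower}, the minimizer $(\Psi,\tau,t)$ has $\int m\tau\le C$.

Outside the unit ball, $\hat\varphi$ is subharmonic and at most $V$. On the
unit sphere it is at most $C$. Thus $\hat\varphi\le C/|x|$ for $|x|\ge1$, and
$\tau$ vanishes for $|x|\ge C$. On its support,
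$\ell^2\tau\lesssim\ell^2m^{3/2}\lesssim m$. The dual form of Hardy's
inequality now gives
\[
 \D[\sigma]\lesssim\int|x|^2\sigma^2\le\int\ell^2\sigma^2
 \lesssim1+\int m\tau\le C.
\]
We have $H[\Psi]=H(\sigma)[\Psi]+\int\varphi\sigma+\D[\sigma]$ and
$\varphi\le Cm+\Vn$. Using \eqref{eq:probecost}, we obtain
\[
 H[\Psi]\le\min\F-\Cost_m(\tau)+\int(Cm+\Vn)\sigma+\D[\sigma]\le E^\eps+C.
\]
The vector $\Psi$ has fewer than $Z$ electrons, so $E_n\le H[\Psi]$. Let
$\eps\downarrow0$.
\end{proof}

\appendix
\section{Admissibility of the usual pictures}\label{app:pictures}

We verify (A1)--(A4), with $\theta$ depending only on $\kappa$, for the
systems in Corollary~\ref{cor:molecules}. The atoms of
Corollary~\ref{cor:atoms} are the case $K=1$, $V_{\rm scr}=0$, in which the
left side of \eqref{eq:geometry} vanishes. We use three known results.
\begin{enumerate}
\item If all $Z_k<c$, then $D_0-V$ is self-adjoint on
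 $\{\xi\in H^{1/2}:(D_0-V)\xi\in L^2\}$ \cite{Nenciu,Klaus}.
\item If $Z_k\le\kappa c$ with $\kappa<1$, this realization of
 $D_k=D_0-Z_k/r_k$ satisfies $|D_k|\ge\sqrt{1-\kappa^2}\,c^2$. It also
 satisfies $|D_k|\ge\theta_\kappa|D_0|$ for some $\theta_\kappa>0$
 \cite[Corollary~1.2]{MM}.
\item On the range of $\Lambda_0$, one has $\kappa_{\rm B}c/|x|\le|D_0|$ as
 forms \cite{EPS,Tix}.
\end{enumerate}
Condition (A2) is clear in all cases. In the free picture with
$\alpha Z\le\kappa<\kappa_{\rm B}$, conditions (A1) and (A3) are immediate,
and (A4) follows by summing (3) over the nuclei.

Now assume \eqref{eq:geometry}, and denote the maximum in it by $\Gamma$. If
$R_k$ is a nucleus nearest to $x$, then $r_l\ge|R_k-R_l|/2$ for $l\ne k$. So
$V-Z_k/r_k\le2\Gamma$ at $x$, which proves (A1).

Choose a Lipschitz partition $\sum_{j=0}^K\chi_j^2=1$ with
$\sum_j|\nabla\chi_j|^2\le(2\pi/R_{\min})^2$. For $k\ge1$, require $\chi_k=1$
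on $\{r_k\le R_{\min}/4\}$ and $\chi_k=0$ on $\{r_k\ge R_{\min}/2\}$. For an
atom take $\chi_1=1$. On the support of $\chi_0$ one has
$V\le4c/R_{\min}+2\Gamma$.

\smallskip\noindent\textit{The Furry and screened pictures.}\quad
Let $D=D_0-V+V_{\rm scr}$ on the domain in (1). By \eqref{eq:geometry},
\[
 \Bigl(\sum_{j=0}^K\norm{D_j\chi_j\xi}^2\Bigr)^{1/2}
 \le\norm{D\xi}+\frac{1-\kappa}2c^2\norm\xi.
\]
By (2), the left side is at least $(1-\kappa)c^2\norm\xi$. It is therefore at
most $2\norm{D\xi}$. Interpolation with
$\sum_j\norm{\chi_j\xi}^2=\norm\xi^2$ gives
$\sum_j|D_j|[\chi_j\xi]\le2|D|[\xi]$. Since $R_{\min}\ge1/c$, interpolation
for the map $(\xi_j)\mapsto\sum_j\chi_j\xi_j$ gives
$\norm\xi_+^2\lesssim\sum_j\norm{\chi_j\xi}_+^2$. Together with (2), these
bounds prove (A3). On $\h$ we have $D_0-V=|D|-V_{\rm scr}$ as forms, which
proves (A4).

\smallskip\noindent\textit{The free picture.}\quad
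Only (A4) needs proof. The IMS formula gives
$\sum_j\norm{D_0\chi_j\xi}^2\le\norm{D_0\xi}^2+c^4\norm\xi^2$. By
interpolation, $\sum_j\norm{\chi_j\xi}_+^2\le\norm\xi_+^2+c^2\norm\xi^2$. For
$\xi=\Lambda_0\xi$, (3) and Kato's inequality give
\[
 \norm{(Z_k/r_k)^{1/2}\chi_k\xi}\le(\kappa/\kappa_{\rm B})^{1/2}
 \norm{\chi_k\xi}_++C\norm{[\Lambda_0,\chi_k]\xi}_+.
\]
For an atom the commutator vanishes. Otherwise apply Lemma~\ref{lem:comm}
for $\Lambda_0$, whose constants are absolute, with
$g_k=CR_{\min}^{-1}(1+r_k/R_{\min})^{-2}$. By packing,
$\sum_kg_k^2\lesssim c^2$. Since $V\le\sum_k\chi_k^2Z_k/r_k+c^2$, we obtain
\[
 V[\xi]\le\tfrac12(1+\kappa/\kappa_{\rm B})\norm\xi_+^2+C_\kappa c^2\norm\xi^2,
\]
which is (A4).

\end{document}
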